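\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]

\title{The Blaschke Condition and Finite Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Our aim is to decide whether the Henkin-Skoda theorem extends to pseudoconvex domains of finite type. That theorem ([H], [Sk]) concerns a strongly pseudoconvex domain with trivial topology. It says that a complex hypersurface is the zero set of a function in the Nevanlinna class exactly when it satisfies the Blaschke condition. Since the 1970s it has been extended to several classes of weakly pseudoconvex domains, leaving open whether finite type alone suffices in three or more dimensions. We show that it does not. A counterexample is the domain in $\mathbb{C}^3$ given by
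$$ {\rm Re}(z_3) + |z_1^3 - z_3 z_2^2|^2 + |z_2|^6 + |z|^8 < 0. \eqno (1) $$

We begin with the definitions and with the cases where the theorem is known. We then turn to one variable, where a phenomenon discovered by Lindel\"of supplies the obstruction.

The main result is Theorem 6.1. In each dimension $n \ge 3$ it gives a bounded contractible pseudoconvex domain, with polynomial defining function and a single weakly pseudoconvex boundary point, on which the Blaschke condition is not sufficient. The type is six when $n=3$. When $n \ge 4$ it is four, the least value possible at a weakly pseudoconvex point. On these domains no condition on the area of a hypersurface, measured against the distance to the boundary, can characterize the zero sets. In Theorem 7.1 we show that the Blaschke condition also fails to be sufficient on a smooth pseudoconvex domain in $\mathbb{C}^2$, necessarily of infinite type.

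The idea behind (1) comes from Examples 6.1 and 7.1 of Catlin and D'Angelo [CD], which develop examples from [D1] and [C]. There the normal variable serves as a coefficient in the defining equation. Each slice at a small height then carries a long complex curve which the type at the origin does not detect, and a further term limits the length of the curve. Catlin and D'Angelo use the lengths of these curves to prescribe the best exponent in a subelliptic estimate. We replace their smooth curves by cusps, and we use the way in which volume is distributed along them.

\section{Definition of the Nevanlinna Class}

Let $\Omega \subset \mathbb{C}^n$ be a smoothly bounded domain with defining function $r$, and let $\delta(z)$ be the distance from $z$ to $b\Omega$. We write $dV$ for Lebesgue measure in any dimension, $d\sigma$ for surface measure on a real hypersurface, and $dA$ for the Hausdorff measure of dimension $2n-2$. The letters $c$ and $C$ denote positive constants which may change from line to line.

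\begin{definition} A holomorphic function $f$ on $\Omega$ belongs to the {\it Nevanlinna class} $N(\Omega)$ if $\log^+|f|$ has a harmonic majorant. A complex hypersurface $X$ in $\Omega$ satisfies the {\it Blaschke condition} if
$$ \int_X \delta \, dA < \infty. \eqno (2) $$
\end{definition}

When we call $X$ the zero set of $f$ we mean only that $X = f^{-1}(0)$. Allowing arbitrary multiplicities makes our negative results stronger.

We need two standard facts; see [St] for background. Fix $p \in \Omega$. The Poisson kernels of the domains $\{r < -\epsilon\}$, with pole at $p$, lie between two positive constants for all small $\epsilon \ge 0$. Also, the Green function of $\Omega$ with pole at $p$ is at least $c\delta$.

Suppose that $f \in N(\Omega)$ is not identically zero, and choose $p$ with $f(p) \ne 0$. The harmonic majorant bounds the integrals of $\log^+|f|$ over the sets $\{r = -\epsilon\}$. The sub-mean value inequality at $p$ then bounds the integrals of the negative part. Thus, for all small $\epsilon > 0$,
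$$ \int_{\{r=-\epsilon\}} \big|\log|f|\big| \, d\sigma \le C_f, \qquad \int_{\{-\epsilon < r < 0\}} \big|\log|f|\big| \, dV \le C_f \, \epsilon. \eqno (3) $$

Suppose next that $f$ is holomorphic near ${\overline \Omega}$ and $f(p)=1$. By the Poincar\'e-Lelong formula, $\Delta \log|f|$ is $2\pi$ times the area measure of the zero set, counted with multiplicity. Green's formula therefore gives
$$ \int_{\Omega \cap f^{-1}(0)} \delta \, dA \le C \int_{b\Omega} \log^+|f| \, d\sigma, \eqno (4) $$
where $C$ depends only on $\Omega$ and $p$. The same reasoning on the domains $\{r < -\epsilon\}$ shows that (2) is necessary for $X$ to be the zero set of a function in $N(\Omega)$.

\section{domains where the Blaschke condition suffices}

The following statement collects the principal positive results. We do not use it in the proofs.

\begin{theorem} Let $\Omega \subset \mathbb{C}^n$ be smoothly bounded, pseudoconvex, and contractible. Every complex hypersurface satisfying (2) is the zero set of a function in $N(\Omega)$ in each of the following cases:

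1) $\Omega$ is strongly pseudoconvex.

2) $n=2$ and $\Omega$ is of finite type.

3) $\Omega$ is convex, or more generally lineally convex, and of finite type. \end{theorem}

Henkin [H] and Skoda [Sk] proved 1) independently, and Bonami and Charpentier [BC] treated complex ellipsoids. Part 2) is due to Chang, Nagel, and Stein [CNS]. For convex domains, Bruna, Charpentier, and Dupain [BCD] obtained 3) under an additional hypothesis, which was removed by Cumenge [Cu] and by Diederich and Mazzilli [DM]. The lineally convex case is in [CDM].

These proofs rest on $L^1$ estimates for ${\overline \partial}$. Sup-norm estimates for ${\overline \partial}$ are known to fail on some smooth pseudoconvex domains, by work of Sibony [Si] and Berndtsson [B]. Du [Du] has recently shown that they can fail on real-analytic domains in every dimension $n \ge 3$. The domains in [Du] have type sixteen, and their slices also extend along a cusp. These results concern bounded solutions rather than zero sets. We know of no earlier counterexample to the sufficiency of (2) on a contractible smoothly bounded pseudoconvex domain.

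\section{zeros on a ray}

There is an entire function of exponential type with zeros at $-1, 2, -3, 4, \dots$, but there is none whose zero set is $\{1, 2, 3, \dots\}$. This contrast is a case of Lindel\"of's theorem [L] on functions of integer order. We need a version on a finite disk, and we obtain it from the first Fourier coefficient of the logarithm of the modulus, as in the method of Rubel and Taylor [RT].

For positive $\rho$ and $j$, the power series of the logarithm gives
$$ {1 \over \pi} \int_0^{2\pi} \log\Big|1 - {\rho e^{i\theta} \over j}\Big| \cos\theta \, d\theta = - \min \Big({\rho \over j}, {j \over \rho}\Big). \eqno (5) $$
Summing over $j$ and dividing by $\rho$ leads to functions of the form
$$ \gamma(\rho) = \gamma_0 + \sum_{1 \le j < \rho} \nu_j \Big({1 \over j} - {j \over \rho^2}\Big), \eqno (6) $$
where $\gamma_0$ is real and each $\nu_j \ge 1$. Such a function is continuous. If $\rho > 2$ is not an integer, then
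$$ \rho \gamma'(\rho) \ge {2 \over \rho^2} \sum_{1 \le j<\rho} j \ge {\rho - 1 \over \rho} \ge {1 \over 2}. $$
Hence, whatever $\gamma_0$ and the $\nu_j$ may be,
$$ |\gamma(\rho_1)| + |\gamma(\rho_2)| \ge {1 \over 2} \log {\rho_2 \over \rho_1} \qquad (2 \le \rho_1 \le \rho_2). \eqno (7) $$

\begin{lemma} Let $2 \le R_1 < R_2$. Suppose that $\phi$ is holomorphic for $|\zeta| < R_2$ and that its zeros are precisely the positive integers in this disk, with any multiplicities. Then
$$ \int_{R_1 < |\zeta| < R_2} {\big|\log|\phi(\zeta)|\big| \over |\zeta|^3} \, dV \ge {\pi \over 8} \Big(\log {R_2 \over R_1}\Big)^2. \eqno (8) $$
\end{lemma}

\begin{proof} Write $\phi = e^H \prod_{j<R_2} (1 - \zeta/j)^{\nu_j}$ with $H$ holomorphic. By (5),
$$ {1 \over \pi} \int_0^{2\pi} \log|\phi(\rho e^{i\theta})| \cos\theta \, d\theta = \rho \gamma(\rho), $$
where $\gamma$ has the form (6) and $\gamma_0 = {\rm Re}\, H'(0) - \sum_{j<R_2} \nu_j/j$. The left side of (8) is therefore at least $\pi \int_{R_1}^{R_2} |\gamma(\rho)| \, d\rho/\rho$. Put $L = \log(R_2/R_1)$. By (7) we have $|\gamma(\rho)| + |\gamma(e^{L/2}\rho)| \ge L/4$ for $R_1 < \rho < e^{L/2} R_1$. Integrating this inequality against $d\rho/\rho$ gives (8). \end{proof}

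Our hypersurfaces will be inverse images of the two sequences of integers above.

\begin{proposition} Let $\Omega$ be smoothly bounded. Let $F_1, F_2, \dots$ be holomorphic near ${\overline \Omega}$ and vanish at a common point $p \in \Omega$. Put $m_k = \int_{b\Omega} |F_k| \, d\sigma$, and assume that $\sum m_k < \infty$. Define subsets of $\Omega$ by
$$ X_k = \bigcup_{j \ge 1} \{F_k = j\}, \qquad X = \bigcup_k X_k, \qquad Y = \bigcup_k \bigcup_{j \ge 1} \{F_k = (-1)^j j\}. \eqno (9) $$
Then:

1) The unions in (9) are locally finite, and $X$ is the zero set of a holomorphic function.

2) $Y$ is the zero set of a function in $N(\Omega)$.

3) $\int_{X_k} \delta \, dA \le C m_k$. In particular, $X$ satisfies the Blaschke condition.
\end{proposition}

\begin{proof} Let $U_k$ be the Poisson integral of $|F_k|$. Then $|F_k| \le U_k$ and $U_k(p) \le C m_k$. By Harnack's theorem, $\sum U_k$ converges locally uniformly to a harmonic function $U$. Thus $\sum |F_k|$ converges locally uniformly, the unions are locally finite, and $\prod_k \Gamma(1 - F_k)^{-1}$ converges to a function with zero set $X$. This proves 1).

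Consider the entire function
$$ \Psi(\zeta) = \prod_{j \ge 1} \Big(1 + {\zeta \over 2j-1}\Big)\Big(1 - {\zeta \over 2j}\Big) = \prod_{j \ge 1} \Big(1 + {\zeta - \zeta^2 \over 2j(2j-1)}\Big). $$
Its zeros are the numbers $(-1)^j j$, and $\Psi(0)=1$. With $t = |\zeta| + |\zeta|^2$ we have
$$ \log|\Psi(\zeta)| \le \sum_{j \ge 1} \log\Big(1 + {t \over j^2}\Big) \le \min(2t, \pi \sqrt{t}) \le 5|\zeta|. $$
Hence $f = \prod_k \Psi(F_k)$ converges, has zero set $Y$, and satisfies $\log^+|f| \le 5U$. This proves 2). Finally, $\Psi(F_k)\Psi(-F_k)$ vanishes on $X_k$, equals $1$ at $p$, and has modulus at most $e^{10|F_k|}$. Thus 3) follows from (4). \end{proof}

Suppose now that $z_1$ ranges over an annulus whose radii have ratio $e^L$, and that the relevant measure is $|z_1|^{-3} dV$. For $F = \lambda z_1$, the integral of $|F|$ has size $|\lambda| L$, and this quantity governs the Blaschke condition. The lower bound from Lemma 4.1 has size $|\lambda| L^2$. It remains to find domains in which this measure occurs on annuli with $L$ unbounded.

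\section{families of cusps}

Volume spread evenly over many scales is also the source of the logarithm in Herbort's example [He] for the Bergman kernel. We require the particular density $|z_1|^{-3}$, and a thin neighborhood of a cusp provides it.

\begin{example} Let $n \ge 3$. Write $z = (z_1, z', w)$, where $z' = (z_2, \dots, z_{n-1})$ and $w = z_n$. We define a map $h$ with values in $\mathbb{C}^{n-2}$ and a function $g$. When $n=3$ put
$$ h = z_1^3 - w z_2^2, \qquad g = z_2^3. \eqno (10.1) $$
When $n \ge 4$ put
$$ h = (z_2^2 - z_1 z_3, \ z_1^2 - w z_3, \ z_4, \dots, z_{n-1}), \qquad g = z_3^2, \eqno (10.2) $$
where the entries after the second are absent if $n=4$. Let $\Omega = \{r<0\}$, where
$$ r(z) = {\rm Re}(w) + |h(z)|^2 + |g(z)|^2 + |z|^8. \eqno (11) $$
\end{example}

For $n=3$ this domain is (1). In both cases $(g,h)$ is, after reordering the variables, a triangular system in the sense of [CD], with $w$ as a coefficient. For fixed $w \ne 0$ the curve $h=0$ is the cusp $w z_2^2 = z_1^3$. The term $|z|^8$ plays the part of the last term in Example 7.1 of [CD]: it grows with the height $|w|$ and prevents the type from jumping near the origin.

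We use the type of [D2], the supremum of the normalized orders of contact of holomorphic curves with the boundary.

\begin{proposition} The domain $\Omega$ is contractible and lies in the unit ball. Its boundary is smooth, pseudoconvex, and strongly pseudoconvex except at the origin. The type at the origin is $6$ when $n=3$ and $4$ when $n \ge 4$. \end{proposition}

\begin{proof} On $\Omega$ we have $|z|^8 < -{\rm Re}(w) \le |z|$, and hence $|z|<1$. The function $Q = r - {\rm Re}(w)$ is a sum of nonnegative homogeneous polynomials of degree at least two. At a boundary point $z \ne 0$, the derivative of $r(tz)$ at $t=1$ is therefore at least ${\rm Re}(w) + 2Q = Q > 0$. At the origin $dr = d\,{\rm Re}(w)$. Thus the boundary is smooth.

For $z \ne 0$, the quotient $Q(tz)/t$ increases from $0$ to $\infty$ on $(0,\infty)$. Hence $\Omega$ is a union of open segments issuing from the origin, one for each direction with ${\rm Re}(w)<0$. It deformation retracts onto a copy of an open hemisphere, and so it is contractible. Each term of $r$ is plurisubharmonic, and $|z|^8$ is strictly so away from the origin.

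Let $z(\zeta)$ be a holomorphic curve vanishing to order $\nu$ at $0$. The harmonic term in (11) cannot cancel the squared moduli. Hence the pullback of $r$ vanishes to order
$$ \min \big({\rm ord}\, w, \ 2\,{\rm ord}\,(h,g), \ 8\nu \big). $$
If ${\rm ord}\, w = \nu$, the order of contact is $1$. Otherwise the leading coefficient of the curve lies in the hyperplane $w=0$. The components of $(h,g)$ are homogeneous, and their only common zero in that hyperplane is the origin. One of them therefore vanishes along the curve to order at most $3\nu$ when $n=3$, and at most $2\nu$ when $n \ge 4$. The type is thus at most $6$ or $4$ respectively, and the $z_1$-axis attains these values. \end{proof}

We next use $s = h(z)$ in place of $z'$. Fix $z_1$ and $w \ne 0$. When $n \ge 4$, the equation $h(z) = s$ determines $z_3 = (z_1^2 - s_2)/w$ and $z_4, \dots, z_{n-1}$. In all dimensions it then reduces to $w z_2^2 = q$, where
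$$ q = z_1^3 - s_1 \quad (n=3), \qquad q = z_1^3 - s_2 z_1 + w s_1 \quad (n \ge 4). \eqno (12) $$
There are thus two solutions $z'_+$ and $z'_-$, differing in the sign of $z_2$. The Jacobian determinant of $z' \mapsto h$ is $-2wz_2$, whose squared modulus is $4|w||q|$. For nonnegative measurable $u$ we obtain
$$ \int u(z') \, dV(z') = \int {u(z'_+) + u(z'_-) \over 4|w||q|} \, dV(s). \eqno (13) $$

In the rest of this section $a>0$ is small, $\ell = \log(1/a)$, and constants do not depend on $a$. Put $\beta = 4/3$ when $n=3$ and $\beta = 5/3$ when $n \ge 4$. Let $E_a$ be the set of all $z \in \mathbb{C}^n$ satisfying
$$ |w - ia + 5a^8| < a^8, \qquad |h(z)| < a^4, \qquad |z_1| < a^{\beta - 1/12}. \eqno (14) $$
This set is a tube around a piece of the cusp at height $a$.

\begin{lemma} On $E_a$ we have $-6a^8 < r < 0$. At points of $E_a$ where $|z_1| \ge a^\beta$ we also have $|q| \le 4|z_1|^3$. \end{lemma}

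\begin{proof} Note that $|w|/a$ tends to $1$ uniformly on $E_a$ as $a$ tends to $0$. When $n=3$ we have $|z_1| < a^{5/4}$, and hence
$$ |z_2|^2 = |q|/|w| \le 4a^{11/4}, \qquad |g|^2 \le 64 a^{33/4}. $$
When $n \ge 4$ we have $|z_1| < a^{19/12}$, and hence
$$ |z_3| \le 4a^{13/6}, \qquad |g|^2 \le 256 a^{26/3}, \qquad |z_2|^2 \le a^4 + 4a^{15/4}. $$
In both cases every coordinate except $w$ is $o(a)$. For small $a$ it follows that $|g|^2 < a^8$ and $|z|^8 < 2a^8$. Since $|h|^2 < a^8$ and $-6a^8 < {\rm Re}(w) < -4a^8$, the first assertion holds.

Now suppose that $|z_1| \ge a^\beta$. When $n=3$ we have $|s_1| < a^4 \le |z_1|^3$. When $n \ge 4$ we have $|s_2| < a^4 \le |z_1|^2$ and $|ws_1| < 2a^5 \le 2|z_1|^3$. The second assertion follows from (12). \end{proof}

We also need a holomorphic function concentrated near $E_a$. Put
$$ \Phi_a(z) = a^{9-8n} \, z_1 \Big({a^8 \over a^8 + ia - w}\Big)^{2n}, \qquad T = |a^8 + ia - w|. \eqno (15) $$
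On ${\overline \Omega}$ we have
$$ T \ge a^8 - {\rm Re}(w) \ge a^8 + |h|^2 + |z|^8. \eqno (16) $$
Thus $\Phi_a$ is holomorphic near ${\overline \Omega}$, and $|\Phi_a| \le a^{9-8n}$ on ${\overline \Omega}$.

\begin{lemma} At points of ${\overline \Omega}$ where $T \ge a^4$ we have $|\Phi_a| \le a^9$. Furthermore,
$$ \int_{b\Omega} |\Phi_a| \, d\sigma \le C \ell. \eqno (17) $$
\end{lemma}

\begin{proof} The first statement is immediate from (15). For the second, choose a cutoff function $0 \le \chi \le 1$, equal to $1$ near the origin and supported where $\partial r/\partial \, {\rm Re}(w) \ge 1/2$. Apply the divergence theorem to the Lipschitz vector field $\chi |\Phi_a| \, \partial/\partial\,{\rm Re}(w)$. We have $|\partial \Phi_a/\partial w| = 2n|\Phi_a|/T$, and $T$ is bounded. Where $\chi \ne 1$, (16) shows that $T \ge a^4$ for small $a$. Therefore
$$ \int_{b\Omega} |\Phi_a| \, d\sigma \le C + C \int_\Omega {|\Phi_a| \over T} \, dV. \eqno (18) $$
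Where $T \ge a^4$, the last integrand is at most $a^5$.

Fix $w$ with $a^8 \le T < a^4$, and let $\Omega_w$ be the corresponding slice of $\Omega$. Put $\tau = T^{1/2}$. Then $a/2 < |w| < 2a$ and $a^4 \le \tau < a^2$. By (13) and (16),
$$ \int_{\Omega_w} |z_1| \, dV \le {1 \over a} \int_{|z_1|<1} \int_{|s|<\tau} {|z_1| \over |q|} \, dV(s) \, dV(z_1). \eqno (19) $$
Put $b=1$ when $n=3$ and $b=a$ when $n \ge 4$. The coefficient of $s_1$ in $q$ has modulus between $b/2$ and $2b$. We split the double integral at $|z_1| = 2(b\tau)^{1/3}$.

In the outer region, the term of $q$ containing $s_1$ has modulus at most $|z_1|^3/4$. When $n \ge 4$, the inequality $\tau < a^2$ also gives $|s_2| \le (a\tau)^{2/3} \le |z_1|^2/4$. Hence $|q| \ge |z_1|^3/2$. Since $b\tau \ge a^5$, this region contributes at most $C\tau^{2n-4} \ell$.

In the inner region we integrate first in $s_1$. The integral of $1/|q|$ over $|s_1|<\tau$ is at most $4\pi\tau/b$. The other components of $s$ contribute $C\tau^{2n-6}$, and the integral of $|z_1|$ is $Cb\tau$. This region therefore contributes at most $C \tau^{2n-4}$.

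Thus (19) is at most $C \ell \, T^{n-2}/a$. Integrating in $w$ gives
$$ \int_{\Omega \cap \{T<a^4\}} {|\Phi_a| \over T} \, dV \le C \ell \, a^{8-8n} \int_{T \ge a^8} T^{n-3} \Big({a^8 \over T}\Big)^{2n} dV(w) \le C\ell. $$
Together with (18), this estimate proves (17). \end{proof}

\section{failure on domains of finite type}

We can now prove the main result. The choice $\Lambda = 1$ gives the Blaschke condition itself.

\begin{theorem} Let $n \ge 3$, and let $\Omega$ be the domain defined by (11). Let $\Lambda : (0,1] \to [1,\infty)$ be nonincreasing, with $\Lambda(t) = o(\log(1/t))$ as $t$ tends to $0$. There are closed nonsingular complex hypersurfaces $X$ and $Y$ in $\Omega$ with the following properties:

1) $\int_X \delta \, \Lambda(\delta) \, dA < \infty$.

2) $X$ is the zero set of a holomorphic function, but of no function in $N(\Omega)$.

3) $Y$ is the zero set of a function in $N(\Omega)$.

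4) For each Borel set $B \subset \mathbb{R}$, the sets $X \cap \{\delta \in B\}$ and $Y \cap \{\delta \in B\}$ have the same area.
\end{theorem}

\begin{proof} Choose a sequence $a_k$, with $a_1$ small and $a_{k+1} \le a_k/4$, such that $\ell_k = \log(1/a_k)$ satisfies
$$ \ell_k \ge k^3 \Lambda(a_k^{18n}). \eqno (20) $$
The hypothesis on $\Lambda$ makes this choice possible. Put
$$ \mu_k = k \, \ell_k^{-2}, \qquad F_k = \mu_k \Phi_{a_k}. $$
Then $\ell_k^{-2} \le \mu_k \le 1$. Each $F_k$ vanishes at the point $(0, \dots, 0, -1/2)$ of $\Omega$. By (17) and (20),
$$ m_k = \int_{b\Omega} |F_k| \, d\sigma \le C k/\ell_k \le C k^{-2}. \eqno (21) $$
We define $X_k$, $X$, and $Y$ by (9). Proposition 4.1 gives 3) and the first half of 2).

By Lemma 5.2, the inequality $|F_k| \ge 1$ can hold in $\Omega$ only when $w$ lies in the disk
$$ W_k = \{ w : |a_k^8 + ia_k - w| < a_k^4 \}. $$
These disks are pairwise disjoint. The sheets $\{F_k = j\}$, for nonzero integers $j$, are therefore pairwise disjoint. Each is nonsingular, because $\partial F_k/\partial z_1$ never vanishes. Hence $X$ and $Y$ are nonsingular.

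The unitary map which multiplies $z_1$ by $-1$ and $z_2$ by $i$ preserves $r$ and changes the sign of each $F_k$. We obtain $Y$ from $X$ by applying this map to the sheets with $j$ odd. This proves 4).

We next prove 1), by splitting $X_k$ at $\delta = a_k^{18n}$. By Proposition 4.1, (20), and (21), the part where $\delta \ge a_k^{18n}$ contributes at most
$$ C \Lambda(a_k^{18n}) \, k/\ell_k \le Ck^{-2}. $$
On the other part we have $\delta \Lambda(\delta) \le C\delta^{1/2} \le C a_k^{9n}$. The set $X_k$ has at most $a_k^{-8n}$ sheets. Each lies in an algebraic hypersurface of degree $2n$, and so has area at most $C$ in the unit ball, by Crofton's formula. This part therefore contributes at most $Ca_k^n$. Summing over $k$ proves 1).

It remains to finish 2). Suppose that $f \in N(\Omega)$ has zero set $X$. Fix a large $k$, and write $a = a_k$ and $\ell = \ell_k$. Fix $w$ and $s$ with $|w - ia + 5a^8| < a^8$ and $|s| < a^4$. For $|z_1| < a^{\beta - 1/12}$, the two points $(z_1, z'_\pm, w)$ lie in $E_a$, and hence in $\Omega$ by Lemma 5.1. Put
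$$ \phi(z_1) = f(z_1, z'_+, w) \, f(z_1, z'_-, w). $$
This function is continuous, and it is holomorphic away from the finitely many zeros of $q$. Hence it is holomorphic on the whole disk.

For our fixed $w$ we have $F_k = \lambda z_1$, where $\lambda$ is a constant. Since $T < 7a^8$, formula (15) gives
$$ |\lambda| \ge 7^{-2n} \mu_k \, a^{9-8n}. \eqno (22) $$
Since $w \in W_k$, no $X_i$ with $i \ne k$ meets this slice. Thus $\phi(z_1) = 0$ if and only if $\lambda z_1$ is a positive integer. By (22) we have $|\lambda| a^\beta \ge 2$ when $k$ is large. We apply Lemma 4.1 in the variable $\zeta = \lambda z_1$, with $R_1 = |\lambda| a^\beta$ and $R_2 = |\lambda| a^{\beta - 1/12}$. It gives
$$ \int_{a^\beta < |z_1| < a^{\beta - 1/12}} {\big|\log|\phi(z_1)|\big| \over |z_1|^3} \, dV(z_1) \ge c \, |\lambda| \, \ell^2 \ge c \, k \, a^{9-8n}. \eqno (23) $$

On this annulus $4|w||q| \le 32 a|z_1|^3$, by Lemma 5.1. Also $\big|\log|\phi|\big|$ is at most the sum of the values of $\big|\log|f|\big|$ at the two points. We now use (13) and integrate (23) over $s$ and $w$, which range over sets of measure $ca^{8n-16}$ and $\pi a^{16}$. The result is
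$$ \int_{E_a} \big|\log|f|\big| \, dV \ge c \, a^{-1} \, a^{8n} \, k \, a^{9-8n} = c \, k \, a^8. \eqno (24) $$
On the other hand, $E_a$ lies in the strip $\{-6a^8 < r < 0\}$. By (3), the left side of (24) is at most $6C_f a^8$. Since $c$ does not depend on $k$, we have a contradiction. \end{proof}

By 3) and 4), the Blaschke condition cannot be repaired on $\Omega$ by changing the weight in (2). No weight gives a condition which is both necessary and sufficient.

The failure is not visible in the model at any one boundary point. For the domain (1), give $z_1$ and $z_2$ weight one and $z_3$ weight six. The terms of lowest weight are ${\rm Re}(z_3) + |z_1|^6 + |z_2|^6$, a convex function, and every other boundary point is strongly pseudoconvex. As with the exponents in [CD], the conclusion is determined by a family of curves approaching the origin.

\section{failure in two dimensions}

By part 2) of Theorem 3.1, a counterexample in $\mathbb{C}^2$ must have points of infinite type. This leaves us free to choose the defining function separately at each scale. We add together small subharmonic functions, each detected by one high power of the second variable. Hartogs domains built in this manner were used for sup-norm estimates in [Si] and [B].

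\begin{example} Let $\psi$ be the smooth radial function on $\mathbb{C}$ such that $\psi = 0$ for $|z| \le 1$ and
$$ \Delta \psi = c \exp\Big(-|z|^2 - {1 \over |z|^2 - 1}\Big) \qquad (|z|>1), $$
where $c$ is chosen to make $\int \Delta \psi \, dV = 6\pi$. Then $\psi$ has positive radial derivative for $|z|>1$, and its derivatives of positive order are bounded. Moreover,
$$ \psi(z) = 3\log^+|z| + O(1). \eqno (25) $$
Put $\epsilon_k = 2^{-2^k}$ and $N_k = 2^{1/\epsilon_k}$. Define
$$ \varphi(z) = \sum_{k \ge 1} {1 \over N_k} \psi\Big({z \over \epsilon_k}\Big), \qquad r(z,w) = |w|^2 e^{2\varphi(z)} + \psi(2z) - 1, \eqno (26) $$
and let $\Omega = \{r<0\} \subset \mathbb{C}^2$.

Since $\sum N_k^{-1} \epsilon_k^{-m}$ converges for every $m$, the function $\varphi$ is smooth. Also $\Delta \varphi > 0$ for $z \ne 0$. The function $r$ is plurisubharmonic and is nondecreasing in $|z|$ and in $|w|$. Its radial derivative is positive where $r=0$. Hence $\Omega$ is a smoothly bounded pseudoconvex complete Reinhardt domain. In particular it is contractible.

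At a boundary point with $zw \ne 0$, the first term of $r$ is strictly plurisubharmonic. At a boundary point with $w=0$, the first term has positive Hessian in $w$ and the second has positive Hessian in $z$. Thus $b\Omega$ is strongly pseudoconvex away from the circle where $z=0$ and $|w|=1$. \end{example}

\begin{theorem} The domain in $\mathbb{C}^2$ defined by (26) contains a complex hypersurface which satisfies the Blaschke condition and is the zero set of a holomorphic function, but is the zero set of no function in the Nevanlinna class. \end{theorem}

\begin{proof} Put $\ell_k = \log(1/\epsilon_k) = 2^k \log 2$ and
$$ F_k(z,w) = \ell_k^{-3/2} \epsilon_k^{-3} \, z \, w^{N_k}. $$
On ${\overline \Omega}$ we have $|w| \le e^{-\varphi(z)}$. Hence (25) gives
$$ |F_k| \le C \ell_k^{-3/2} \min \big(\epsilon_k^{-3}|z|, \ |z|^{-2}\big). $$
The part of $b\Omega$ where $|z| \le 1/2$ is given by $|w| = e^{-\varphi(z)}$, and there $d\sigma$ is comparable to $dV(z) \, d(\arg w)$. It follows that $\int_{b\Omega} |F_k| \, d\sigma \le C\ell_k^{-1/2}$, which is summable. By Proposition 4.1, the hypersurface $X$ in (9) satisfies the Blaschke condition and is the zero set of a holomorphic function.

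Suppose that $f \in N(\Omega)$ has zero set $X$. The dilates of $b\Omega$ are level sets of a smooth defining function. By (3), for $\kappa<1$ close to $1$,
$$ \int_{b\Omega} \big|\log|f(\kappa z, \kappa w)|\big| \, d\sigma \le C_f. \eqno (27) $$

Fix a large $k$. Choose $\kappa$ as in (27) with $\kappa^{N_k+1} \ge 1/2$. For $\epsilon_k \le t \le \epsilon_k^{1/2}$, let $S_t$ be the torus on which $|z| = \kappa t$ and $|w| = \kappa e^{-\varphi(t)}$. We estimate $\varphi(t)$ from (26). The terms of index less than $k$ vanish, because $\epsilon_k^{1/2} = \epsilon_{k-1}$. The terms of index greater than $k$ have sum $O(1/N_k)$. Hence $N_k \varphi(t) = 3\log(t/\epsilon_k) + O(1)$. The constant value $\rho(t)$ of $|F_k|$ on $S_t$ therefore satisfies
$$ c \, \ell_k^{-3/2} t^{-2} \le \rho(t) \le C \ell_k^{-3/2} t^{-2}. \eqno (28) $$
In particular $\rho(t) \ge 2$ when $k$ is large.

Each nonempty curve $\Omega \cap \{F_i = j\}$ is parametrized by $w$, and along it $r$ is a convex function of $\log|w|$. The curve is therefore connected, and $f$ vanishes along it with some generic multiplicity $\nu_{ij} \ge 1$. Distinct curves meet only at isolated points. Choose $\kappa'$ with $\kappa < \kappa' < 1$. Only finitely many of the curves meet the star-shaped domain $\kappa'\Omega$. On that domain we can write
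$$ f = e^H \prod_{i,j} (1 - F_i/j)^{\nu_{ij}}, \eqno (29) $$
where $H$ is holomorphic and the product runs over those curves. It includes the pair $(k,j)$ whenever $j < \rho(t)$ for some $t$, because the corresponding curve meets the polydisk with distinguished boundary $S_t$.

We use (29) to average $2\log|f| \cos(\arg F_k)$ over $S_t$. For $i \ne k$ we have $N_i \ne N_k$, so the pair $(\arg F_i, \arg F_k)$ is uniformly distributed on the two-torus. The factors with $i \ne k$ thus contribute nothing. In the power series of $H$ only the monomial $zw^{N_k}$ contributes, and it gives a fixed real multiple of $\rho(t)$. The remaining factors are computed by (5). The average is therefore $\rho(t) \gamma(\rho(t))$, where $\gamma$ has the form (6) and does not depend on $t$. By (27) and (28),
$$ C_f \ge c \int_{\epsilon_k}^{\epsilon_k^{1/2}} \rho(t) |\gamma(\rho(t))| \, t \, dt \ge c \, \ell_k^{-3/2} \int_{\epsilon_k}^{\epsilon_k^{1/2}} |\gamma(\rho(t))| \, {dt \over t}. \eqno (30) $$

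For $\epsilon_k \le t \le \epsilon_k^{3/4}$, put $t' = \epsilon_k^{-1/4} t$. By (28) we have $\rho(t)/\rho(t') \ge c\,\epsilon_k^{-1/2}$, and so (7) gives
$$ |\gamma(\rho(t))| + |\gamma(\rho(t'))| \ge \ell_k/4 - C. $$
This range of $t$ has measure $\ell_k/4$ with respect to $dt/t$. The last integral in (30) is therefore at least $c\,\ell_k^2$. Thus $C_f \ge c\,\ell_k^{1/2}$ for all large $k$, which is impossible. \end{proof}

Together with Theorem 3.1, these results determine the dimensions in which the Henkin-Skoda theorem holds for all contractible pseudoconvex domains of each kind. For smooth domains it holds only when $n=1$, and for domains of finite type only when $n \le 2$. Our examples leave two further matters undecided. One is the case of type four in $\mathbb{C}^3$. The other is whether the condition $\int_X \delta \, (1 + |\log \delta|) \, dA < \infty$ suffices on every contractible pseudoconvex domain of finite type. By Theorem 6.1, no factor of smaller order than this logarithm can suffice.

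\section*{Bibliography}

[B] Berndtsson, B., A smooth pseudoconvex domain in $\mathbb{C}^2$ for which $L^\infty$-estimates for ${\overline \partial}$ don't hold, Ark. Mat. 31 (1993).

[BC] Bonami, A. and Charpentier, Ph., Solutions de l'\'equation ${\overline \partial}$ et z\'eros de la classe de Nevanlinna dans certains domaines faiblement pseudo-convexes, Ann. Inst. Fourier 32 (1982), 53-89.

[BCD] Bruna, J., Charpentier, Ph., and Dupain, Y., Zero varieties for the Nevanlinna class in convex domains of finite type in $\mathbb{C}^n$, Annals of Math. 147 (1998), 391-415.

[C] Catlin, D., Necessary conditions for subellipticity of the ${\overline \partial}$-Neumann problem, Annals of Math. 117 (1983), 147-171.

[CD] Catlin, D. and D'Angelo, J. P., Subelliptic estimates, arXiv:0906.0009.

[CDM] Charpentier, Ph., Dupain, Y., and Mounkaila, M., Estimates for solutions of the ${\overline \partial}$-equation and application to the characterization of the zero varieties of the functions of the Nevanlinna class for lineally convex domains of finite type, J. Geom. Anal. 24 (2014), 1860-1881.

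[CNS] Chang, D. C., Nagel, A., and Stein, E. M., Estimates for the ${\overline \partial}$-Neumann problem in pseudoconvex domains of finite type in $\mathbb{C}^2$, Acta Math. 169 (1992), 153-228.

[Cu] Cumenge, A., Zero sets of functions in the Nevanlinna or the Nevanlinna-Djrbachian classes, Pacific J. Math. 199 (2001), 79-92.

[D1] D'Angelo, J. P., Subelliptic estimates and failure of semi-continuity for orders of contact, Duke Math. J. 47 (1980), 955-957.

[D2] \underbar{\qquad}, Real hypersurfaces, orders of contact, and applications, Annals of Math. 115 (1982), 615-637.

[DM] Diederich, K. and Mazzilli, E., Zero varieties for the Nevanlinna class on all convex domains of finite type, Nagoya Math. J. 163 (2001), 215-227.

[Du] Du, Yun-Heng, Failure of bounded ${\overline \partial}$-solvability on pseudoconvex domains of finite type, arXiv:2611.03127.

[H] Henkin, G. M., H. Lewy's equation and analysis on a pseudoconvex manifold, II, Math. USSR Sbornik 31 (1977), 63-94.

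[He] Herbort, G., Logarithmic growth of the Bergman kernel for weakly pseudoconvex domains in $\mathbb{C}^3$ of finite type, Manuscripta Math. 45 (1983), 69-76.

[L] Lindel\"of, E., Sur les fonctions enti\`eres d'ordre entier, Ann. Sci. \'Ecole Norm. Sup. 22 (1905), 369-395.

[RT] Rubel, L. A. and Taylor, B. A., A Fourier series method for meromorphic and entire functions, Bull. Soc. Math. France 96 (1968), 53-96.

[Si] Sibony, N., Un exemple de domaine pseudoconvexe r\'egulier o\`u l'\'equation ${\overline \partial} u = f$ n'admet pas de solution born\'ee pour $f$ born\'ee, Invent. Math. 62 (1980), 235-242.

[Sk] Skoda, H., Valeurs au bord pour les solutions de l'op\'erateur $d''$, et caract\'erisation des z\'eros des fonctions de la classe de Nevanlinna, Bull. Soc. Math. France 104 (1976), 225-299.

[St] Stein, E. M., Boundary Behavior of Holomorphic Functions of Several Complex Variables, Princeton Univ. Press, Princeton, 1972.

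\end{document}
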